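\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title[Random differences without arithmetic Kakeya]{Szemer\'edi's theorem with random differences \\ without arithmetic Kakeya}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Dahia recently showed that Szemer\'edi's theorem for $k$-term progressions
  remains true, with high probability, when the common difference must lie in a
  $p$-random subset of $[n]$ with $p \ge C n^{-c/\log\log k}$.
  That proof rests on a construction of Green and Ruzsa for the arithmetic
  Kakeya problem.
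  We give a short proof that needs no such construction.
  Besides Szemer\'edi's theorem, it uses only the Cauchy--Schwarz inequality,
  the Chinese remainder theorem and Chernoff's bound.
  It also gives more: $p \ge n^{-1/2+\eps}$ suffices for every $k$.
\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi's theorem~\cite{S} says that, for fixed $k$ and $\delta > 0$ and
large $n$, any $\delta n$ elements of $[n]$ include a $k$-term arithmetic
progression, or $k$-AP.
The common difference can be confined to quite thin sets: by a theorem of
Bergelson and Leibman~\cite{BL}, one may insist that it is a square, for example.
The problem of Szemer\'edi's theorem with random differences asks how thin a
\emph{random} set of permitted differences can be.

Write $[n]_p$ for the random set that contains each element of $[n]$
independently with probability $p$.
After work of Christ~\cite{C} and of Frantzikinakis, Lesigne and
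Wierdl~\cite{FLW12}, the last three authors~\cite{FLW16} showed that the
differences in $[n]_p$ are enough when $p \ge n^{-1/k+o(1)}$, and conjectured
that the true threshold has order $(\log n)/n$.
Methods from the theory of locally decodable codes lowered the bound to
$n^{-2/k+o(1)}$, in work of Bri\"et, Dvir and Gopi~\cite{BDG} for even $k$ and of
Bri\"et and Castro-Silva~\cite{BC} for odd $k$.
Very recently, Dahia~\cite[Theorem~1.1]{D} proved that
$p \ge C(\delta,k)\, n^{-c/\log\log k}$ suffices, where $c > 0$ is absolute.

We give a simpler proof of Dahia's theorem, in which the exponent turns out not
to depend on $k$ at all.
As in~\cite{D}, let $\cD_k(S)$ be the set of those $d \ge 1$ that occur as the
common difference of a $k$-AP in $S$.

\begin{thm}
  \label{thm:main}
  Fix $k \ge 3$ and $\delta, \eps \in (0,1)$.
  If $p \ge n^{-1/2+\eps}$, then, as $n \to \infty$,
  \[
    \PP\big(\cD_k(S) \cap [n]_p \ne \emptyset
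      \text{ for all } S \subset [n] \text{ with } |S| \ge \delta n\big) \to 1.
  \]
\end{thm}

Since $\log\log k > 0.09$ for $k \ge 3$, the case $\eps = 1/20$ contains Dahia's
theorem, with $c = 1/25$ and $C = 1$.
Theorem~\ref{thm:main} also improves on the exponent $2/k$ for every $k \ge 5$.

The power saving in~\cite{D} comes from a set $Y$ of size $n^{1-c/\log\log k}$
that contains a $k$-AP of every difference in $[n]$.
The intersection of $S$ with a suitable translate of $Y$ serves as a fingerprint
of $S$, and there are few enough fingerprints for a union bound.
Green and Ruzsa~\cite{GR} build $Y$ from the quadratic residues modulo a product
of small primes, estimate its size using bounds for those primes, and then pass
to large $n$ by a digit construction.
We dispense with all of this, at the price of a Cauchy--Schwarz step and
Chernoff's bound.
Our only arithmetic is to solve linear congruences, and no dependence on $k$ has
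to be tracked.
If the arithmetic Kakeya conjecture holds, then no choice of $Y$ could make the
argument of~\cite{D} give an exponent independent of $k$.

Here is the idea.
In a weighted count of $3$-APs $x, x+d, x+2d$, Cauchy--Schwarz lets us replace
the condition $x \in S$, up to a sign, by the condition that $x + \phi(x)$ and
$x + 2\phi(x)$ lie in $S$.
We have a good deal of control over the residues of $\phi$.
Given coprime odd moduli $q_1$ and $q_2$, we can make $x + \phi(x)$ constant
modulo $q_1$ and $x + 2\phi(x)$ constant modulo $q_2$, so that the new condition
looks at $S$ in just two residue classes.
For large $k$ one such replacement saves little.
However, it can be repeated, and the savings accumulate.

Both halves of this step have precedents.
Replacing a function by its dual function through Cauchy--Schwarz is familiar
from the work of Peluse and Prendiville~\cite{P,PP}, and was named
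\emph{stashing} by Manners~\cite{M}.
Making each term of a progression independent of a different coordinate is the
device behind the hypergraph approach to Szemer\'edi's theorem~\cite{FR}.
From Dahia, who follows work of Alon and Pham~\cite{AP} on random Cayley graphs,
we keep the plan of combining supersaturation with a union bound over
fingerprints.
Our counterpart of the small cover in~\cite{D} is a small family of test
functions, one of which detects any reasonably distributed set of differences
for which Szemer\'edi's theorem fails.
Below, a \emph{class modulo $M$} is the intersection of $[n]$ with a residue
class modulo $M$.

\begin{lemma}
  \label{lem:tests}
  Given $k \ge 3$ and $\delta, \eps \in (0,1)$, there are $C > 0$ and
  $\gamma \in (0,1]$ such that, for all large $n$ and all $p \in (0,1]$, there
  are a positive integer $M \le C\sqrt n$ and a family $\cF$ of functions
  $[n] \to [-1,1]$ satisfying the following.
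  \begin{enumerate}[(a)]
    \item $|\cF| \le \exp(C n^{(1+\eps)/2})$.\label{item:size}
    \item Suppose that $D \subset [n]$ has $|D \cap I| \le 2p|I|$ for every class
          $I$ modulo $M$, and that $D \cap \cD_k(S) = \emptyset$ for some
          $S \subset [n]$ with $|S| \ge \delta n$.
          Then some $F \in \cF$ satisfies\label{item:detect}
          \begin{equation}
            \label{eq:detect}
            \sum_{d \in [n]} F(d)\big(p - 1_D(d)\big) \ge \gamma p n.
          \end{equation}
  \end{enumerate}
\end{lemma}

The theorem follows because a random set passes all of these tests.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $D = [n]_p$, and take $C$, $\gamma$, $M$ and $\cF$ from
  Lemma~\ref{lem:tests}.
  For fixed $I \subset [n]$, $F \colon I \to [-1,1]$ and $\beta \in (0,1]$,
  Chernoff's bound\footnote{With $\lambda = \beta/2$, the inequality
  $e^z \le 1+z+z^2$ for $|z| \le 1$ gives
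  $\mathbb{E}\, e^{\lambda F(d)(p - 1_D(d))} \le e^{\lambda^2 p}$.
  Multiply over $d \in I$ and apply Markov's inequality.} states that
  \[
    \PP\Big(\sum_{d \in I} F(d)\big(p - 1_D(d)\big) \ge \beta p|I|\Big)
    \le \exp(-\beta^2 p|I|/4).
  \]
  Each of the $M$ classes $I$ modulo $M$ has $p|I| = \Omega(n^{\eps})$.
  Taking $F = -1$ and $\beta = 1$, we see that with probability $1 - o(1)$ they
  all satisfy $|D \cap I| \le 2p|I|$.
  Taking $I = [n]$ and $\beta = \gamma$, and using~\ref{item:size}, we see that
  the probability that \eqref{eq:detect} holds for some $F \in \cF$ is at most
  \[
    \exp\big(C n^{(1+\eps)/2} - \gamma^2 n^{1/2+\eps}/4\big) = o(1).
  \]
  By~\ref{item:detect}, therefore, with probability $1 - o(1)$ the set $D$ meets
  $\cD_k(S)$ whenever $|S| \ge \delta n$.
\end{proof}

\section{Proof of Lemma~\ref{lem:tests}}

We need two ingredients.
One is Szemer\'edi's theorem itself, in the counting form given by the averaging
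argument of Varnavides.

\begin{thm}[\cite{S,V}]
  \label{thm:count}
  For all $k \ge 3$ and $\delta > 0$ there is $\eta \in (0,1)$ such that, for
  large $n$, every $S \subset [n]$ with $|S| \ge \delta n$ contains at least
  $\eta n^2$ $k$-APs with positive common difference.
\end{thm}

The other is the replacement step described in the introduction.
Call $f \colon \ZZ \to [-1,1]$ \emph{admissible} if it vanishes outside $[n]$.
For admissible $f_1, \ldots, f_k$ and a weight $w \colon [n] \to \mathbb{R}$, put
\begin{equation}
  \label{eq:Lambda}
  \Lambda_w(f_1, \ldots, f_k) = \sum_{d \in [n]} w(d) F(d),
  \qquad \text{where} \qquad
  F(d) = \frac1n \sum_{x \in \ZZ} \prod_{\ell=1}^k f_\ell(x + \ell d).
\end{equation}
Note that $|F(d)| \le 1$.

\begin{lemma}
  \label{lem:replace}
  Let $M \le n$, and suppose that $\sum_{d \in I} |w(d)| \le 1/M$ for every class
  $I$ modulo $M$.
  Let $f_1, \ldots, f_k$ be admissible, and let $i \in [k]$ and $\theta \in \ZZ$.
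  Then there are $M$-periodic maps $s \colon \ZZ \to \{\pm 1\}$ and
  $\phi \colon \ZZ \to [n]$, with $\phi(x) - \theta x$ constant modulo $M$, such
  that the admissible function
  \begin{equation}
    \label{eq:new}
    f_i'(x) = 1_{[n]}(x)\, s(x) \prod_{\ell \ne i} f_\ell\big(x + (\ell - i)\phi(x)\big)
  \end{equation}
  satisfies
  $\Lambda_w(f_1, \ldots, f_i', \ldots, f_k) \ge \Lambda_w(f_1, \ldots, f_k)^2$.
\end{lemma}

\begin{proof}
  In this proof $x$ and $d$ range over $[n]$, while $b$ and $u$ range over
  $\ZZ/M\ZZ$, and congruences are modulo $M$.
  Define
  \[
    P(x,d) = \prod_{\ell \ne i} f_\ell\big(x + (\ell-i)d\big),
    \qquad
    g(x) = \sum_d w(d) P(x,d),
  \]
  and $T(b,d) = \frac1n \sum_{x \equiv b} g(x) P(x,d)$.
  Then $\Lambda := \Lambda_w(f_1, \ldots, f_k) = \frac1n \sum_x f_i(x) g(x)$.
  By Cauchy--Schwarz and the hypothesis on $w$,
  \[
    \Lambda^2 \le \frac1n \sum_x g(x)^2
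    = \sum_u \sum_b \sum_{d \equiv \theta b + u} w(d) T(b,d)
    \le \frac1M \sum_u \sum_b \max_{d \equiv \theta b + u} |T(b,d)|.
  \]
  Fix a $u$ for which the last sum over $b$ is at least $\Lambda^2$.
  For each $b$, let $\phi(b) \equiv \theta b + u$ attain the maximum, and choose
  the sign $s(b)$ so that $s(b) T(b,\phi(b)) \ge 0$.
  Viewing $s$ and $\phi$ as $M$-periodic maps on $\ZZ$, we have
  \[
    \Lambda^2 \le \sum_b s(b) T\big(b, \phi(b)\big)
    = \frac1n \sum_x f_i'(x) g(x)
    = \Lambda_w(f_1, \ldots, f_i', \ldots, f_k),
  \]
  where the last equality holds because $g$ does not involve $f_i$.
\end{proof}

Modulo $M$, the map $x \mapsto x + j\phi(x)$ is affine with slope $1 + j\theta$.
When we apply Lemma~\ref{lem:replace} repeatedly, such maps are composed and their
slopes multiply.
We shall choose the values of $\theta$ so that each resulting product is
divisible by most of the factors of $M$.

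\begin{proof}[Proof of Lemma~\ref{lem:tests}]
  Let $J = \{\pm 1, \ldots, \pm(k-1)\}$, fix $r$ with $(1 - 1/|J|)^r \le \eps$,
  and put $m = |J|^r$.
  Implicit constants depend only on $k$ and $\eps$.

  \smallskip
  \emph{The modulus.}
  Let $L = m!\, \lceil n^{1/(2m)} \rceil$.
  The numbers $1 + L, 1 + 2L, \ldots, 1 + mL$ are coprime to each other and to
  every element of $J$, since their prime factors do not divide $L$ and so
  exceed $m$.
  Label them $q_v$, for $v = (v_1, \ldots, v_r) \in J^r$, and let
  $M = O(\sqrt n)$ be their product.
  For each $t \in [r]$, the Chinese remainder theorem gives an integer $\theta_t$
  with
  \begin{equation}
    \label{eq:theta}
    1 + v_t \theta_t \equiv 0 \pmod{q_v} \qquad \text{for all } v \in J^r.
  \end{equation}

  \smallskip
  \emph{The test functions.}
  Given $D$ and $S$ as in~\ref{item:detect}, put $w = (p - 1_D)/(6pn)$.
  A class $I$ modulo $M$ has $|I| \le 2n/M$, so
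  $\sum_{d \in I} |w(d)| \le 3p|I|/(6pn) \le 1/M$.
  Since $w = 1/(6n)$ on $\cD_k(S)$, Theorem~\ref{thm:count} gives
  $\Lambda_w(1_S, \ldots, 1_S) \ge \eta/6$.

  Start with $f_1 = \cdots = f_k = 1_S$ and perform $r$ rounds.
  In round $t$, replace $f_1, \ldots, f_k$ one after another, using
  Lemma~\ref{lem:replace} with $\theta = \theta_t$.
  The final functions satisfy
  \[
    \Lambda_w(f_1, \ldots, f_k) \ge (\eta/6)^{2^{kr}} =: \gamma,
  \]
  so the function $F$ that they define in~\eqref{eq:Lambda}
  satisfies~\eqref{eq:detect}.
  Let $\cF$ consist of all the functions $F$ that arise in this way as $D$ and $S$
  vary.
  Then~\ref{item:detect} holds.

  \smallskip
  \emph{The count.}
  Call the list of the $kr$ pairs $(s,\phi)$ used above the \emph{record}.
  By periodicity, there are at most $(2n)^{krM}$ records; fix one.
  Substituting the definitions~\eqref{eq:new} into one another expresses each
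  final function as
  \[
    h(x) \prod_{\pi} 1_S\big(\pi(x)\big),
  \]
  where $h$, which collects the signs and cutoffs, and the $O(1)$ maps
  $\pi \colon \ZZ \to \ZZ$ depend only on the record.
  Each $\pi$ is a composition of maps $x \mapsto x + j\phi(x)$ with $j \in J$ and
  $\phi$ in the record.
  Every round contributes at least one map to this composition, because a
  function made in round $t$ refers only to functions made in rounds $t$ and
  $t - 1$, where $1_S$ counts as made in round $0$.
  Hence $\pi$ is affine modulo $M$, and its slope is a multiple of
  \[
    (1 + j_1\theta_1) \cdots (1 + j_r\theta_r)
  \]
  for some $j_1, \ldots, j_r \in J$.
  By~\eqref{eq:theta}, $\pi$ is constant modulo $q_v$ whenever $v_t = j_t$ for
  some $t$.
  This accounts for all but $(|J| - 1)^r \le \eps m$ of the vectors $v$.
  As each $q_v$ is at least $n^{1/(2m)}$, the map $\pi$ is constant modulo an
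  integer of size at least $n^{(1-\eps)/2}$, and so it takes
  $O(n^{(1+\eps)/2})$ values in $[n]$.

  Thus, once the record is fixed, $F$ is determined by the intersection of $S$
  with a fixed set of size $O(n^{(1+\eps)/2})$.
  It follows that
  \[
    \log |\cF| \le krM \log(2n) + O\big(n^{(1+\eps)/2}\big)
    = O\big(n^{(1+\eps)/2}\big),
  \]
  which is~\ref{item:size}.
\end{proof}

\subsection*{AI Use}

The argument and the text of this note were produced by an AI system.

\begin{thebibliography}{99}
\footnotesize

\bibitem{AP}
N.~Alon and H.~T. Pham,
\emph{Random Cayley graphs and random sumsets}, preprint (2025).

\bibitem{BL}
V.~Bergelson and A.~Leibman,
\emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems},
J. Amer. Math. Soc. \textbf{9} (1996), 725--753.

\bibitem{BC}
J.~Bri\"et and D.~Castro-Silva,
\emph{On the threshold for Szemer\'edi's theorem with random differences},
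Electron. J. Combin. \textbf{31} (2024), Paper 4.8.

\bibitem{BDG}
J.~Bri\"et, Z.~Dvir and S.~Gopi,
\emph{Outlaw distributions and locally decodable codes},
Theory Comput. \textbf{15} (2019).

\bibitem{C}
M.~Christ,
\emph{On random multilinear operator inequalities}, preprint (2011).

\bibitem{D}
G.~Dahia,
\emph{Szemer\'edi's theorem with random differences and arithmetic Kakeya},
arXiv:2610.18859 (2026).

\bibitem{FR}
P.~Frankl and V.~R\"odl,
\emph{Extremal problems on set systems},
Random Structures Algorithms \textbf{20} (2002), 131--164.

\bibitem{FLW12}
N.~Frantzikinakis, E.~Lesigne and M.~Wierdl,
\emph{Random sequences and pointwise convergence of multiple ergodic averages},
Indiana Univ. Math. J. \textbf{61} (2012), 585--617.

\bibitem{FLW16}
N.~Frantzikinakis, E.~Lesigne and M.~Wierdl,
\emph{Random differences in Szemer\'edi's theorem and related results},
J. Anal. Math. \textbf{130} (2016), 91--133.

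\bibitem{GR}
B.~Green and I.~Z. Ruzsa,
\emph{On the arithmetic Kakeya conjecture of Katz and Tao},
Period. Math. Hungar. \textbf{78} (2019), 135--151.

\bibitem{M}
F.~Manners,
\emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731 (2021).

\bibitem{P}
S.~Peluse,
\emph{On the polynomial Szemer\'edi theorem in finite fields},
Duke Math. J. \textbf{168} (2019), 749--774.

\bibitem{PP}
S.~Peluse and S.~Prendiville,
\emph{Quantitative bounds in the nonlinear Roth theorem},
Invent. Math. \textbf{238} (2024).

\bibitem{S}
E.~Szemer\'edi,
\emph{On sets of integers containing no $k$ elements in arithmetic progression},
Acta Arith. \textbf{27} (1975), 199--245.

\bibitem{V}
P.~Varnavides,
\emph{On certain sets of positive density},
J. London Math. Soc. \textbf{34} (1959), 358--360.

\end{thebibliography}

\end{document}
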